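\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\newcommand{\HH}{\mathsf{H}}
\newcommand{\RR}{\mathbb{R}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\title{Sharp $L^2$ fractal Strichartz inequalities for the wave equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
The critical Sobolev exponent in the $L^2$ fractal Strichartz inequality for the wave equation is determined in dimension $d=4$, for measures of every dimension $\alpha$. For $d\geq5$ it is determined when $\alpha\leq\frac{d+1}2$ or $\alpha\geq d-\frac2{d-2}$, and the known bounds are improved for all other $\alpha$.
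\end{abstract}

\maketitle

\section{Introduction}
The $L^2$ fractal Strichartz inequalities have the form
\begin{equation}\label{strichartz}
\|u\|_{L^2(\mu)}\lesssim c_\alpha(\mu)^{1/2}\left(\|u(\cdot,0)\|_{H^s}+\|u_t(\cdot,0)\|_{H^{s-1}}\right),
\end{equation}
where $u$ solves the wave equation in $\RR^{d+1}$, $\mu$ is a Borel measure on the unit ball, and $c_\alpha(\mu):=\sup_{x,r}r^{-\alpha}\mu(B(x,r))$. Write $s_d(\alpha,2)$ for the infimum of the exponents $s$ for which \eqref{strichartz} holds. The dual problem concerns the cone $\Gamma^d=\{(\xi,|\xi|):1\leq|\xi|\leq2\}$, and asks for the supremum $\beta(\alpha,\Gamma^d)$ of the exponents $\beta$ such that
\[
\int|\widehat\mu(R\xi)|^2\,d\sigma_\Gamma(\xi)\lesssim\|\mu\|c_\alpha(\mu)R^{-\beta}\quad\text{for all $\mu$ and all $R>0$.}
\]
The two are linked by $\beta(\alpha,\Gamma^d)=d-2s_d(\alpha,2)$; see \cite[Section~5]{harris}.

The problem was solved for $d=2$ by Erdo\u{g}an \cite{erdogan}, and for $d=3$ by Cho, Ham and Lee \cite{cho}. For $d\geq3$, the examples in \cite{cho} give
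\begin{equation}\label{upper}
\beta(\alpha,\Gamma^d)\leq\begin{cases}\alpha&\text{if }0<\alpha\leq d-2\\ \frac{\alpha+d-2}2&\text{if }d-2\leq\alpha\leq d\\ \alpha-1&\text{if }d\leq\alpha\leq d+1,\end{cases}
\end{equation}
and equality was conjectured there. Harris \cite{harris} disproved this for $d\geq6$, and Du, Harris and Li \cite{dhl} extended the range of failure to $\frac{d+1}2<\alpha<d-\frac2{d-3}$. In the positive direction, the refined Strichartz inequality of \cite{harris} gives $\beta(\alpha,\Gamma^d)\geq\alpha-1+\frac{d-\alpha}{d+1}$, and for $d\geq4$,
\begin{equation}\label{known}
\beta(\alpha,\Gamma^d)\geq\left\{\begin{array}{lll}
\alpha&\text{if }0<\alpha\leq\frac{d-1}2&\text{(Mattila \cite{mattila})}\\[2pt]
\frac\alpha2+\frac{d-1}4&\text{if }\frac{d-1}2<\alpha\leq\frac{d+1}2&\text{(Cho, Ham and Lee \cite{cho})}\\[2pt]
\alpha-1+\frac{d-\alpha}{d-1}&\text{if }\frac{d+1}2<\alpha<d&\text{(Harris \cite{harris2})}\\[2pt]
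\alpha-1&\text{if }d\leq\alpha\leq d+1&\text{(Sj\"olin \cite{sjolin}).}
\end{array}\right.
\end{equation}
The third line was recently improved in \cite{dhl} for $\alpha\neq d-1$. Near $\alpha=d$ the bound obtained there is $\alpha-1+\frac{d-\alpha}{d-2}$, and it is sharp when $d=4$ and $\frac{19}5\leq\alpha\leq4$. Related $L^p$ estimates are in \cite{xwang}.

The main result of this paper, proved in Section~\ref{averages}, is that for $d\geq4$ and $0<\alpha\leq d$,
\begin{equation}\label{main}
\beta(\alpha,\Gamma^d)\geq\min\left\{\alpha,\ \frac{\alpha+d-2}2,\ \max\left(\frac{d+1}2,\ \alpha-1+\frac{d+1-\alpha}d\right)\right\}.
\end{equation}
This is strictly stronger than \eqref{known} and the bounds of \cite{dhl} for all $\frac{d-1}2<\alpha<d$, apart from the interval just mentioned in which \cite{dhl} is already sharp. For $d=4$ it completes the solution of the problem:
\begin{equation}\label{four}
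\beta(\alpha,\Gamma^4)=\begin{cases}\alpha&\text{if }0<\alpha\leq2\\ \frac{\alpha+2}2&\text{if }2\leq\alpha\leq4\\ \alpha-1&\text{if }4\leq\alpha\leq5.\end{cases}
\end{equation}
It also proves the conjecture of \cite{bbcr,hkl} on divergence sets for the wave equation in $\RR^{4+1}$. For $d\geq5$ it gives
\begin{equation}\label{higher}
\beta(\alpha,\Gamma^d)=\begin{cases}\alpha&\text{if }0<\alpha\leq\frac{d+1}2\\ \frac{\alpha+d-2}2&\text{if }d-\frac2{d-2}\leq\alpha\leq d.\end{cases}
\end{equation}
The first of these ranges cannot be enlarged, by \eqref{upper} and the counterexample in \cite{harris}. The exact value between the two ranges is not found here; Remark~\ref{sphere} explains the obstacle.

The proof has two external inputs: the decoupling theorem of Bourgain and Demeter \cite{bd}, and the Furstenberg set estimate of Ren and Wang \cite{rw}, which builds on work of Orponen and Shmerkin \cite{os}. Section~\ref{packets} converts a counterexample into a Lipschitz function, which records the mass of boxes adapted to a typical light ray. Sections~\ref{projections} and~\ref{differential} derive inequalities for its gradient, and Section~\ref{weighted} integrates them.

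The closest earlier work in method is that of Zhao and Zhao \cite{zz} on the paraboloid in $\RR^3$. Paths of wave packets, orthogonality at fixed times, the differentiation of a two-parameter branching function, and the combination of \cite{rw} with decoupling in strips all appear there. The use of lower dimensional decoupling in this problem comes from Du and Zhang \cite{dz}. Furstenberg estimates were combined with decoupling by Wang and Wu \cite{ww}, and the entropy arguments are in the spirit of \cite{hs}. The difficulty particular to the cone is that a measure can concentrate on null hyperplanes as well as on light rays. The main new ingredients are a projection inequality relating the two kinds of concentration in every dimension (Proposition~\ref{flag}), and a maximum principle based on the fact that each kind is monotone along a family of lines in the space of scales (Theorem~\ref{low}).

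\subsection{Notation}
Let $n=d-1$. Points of $\RR^{d+1}$ are written $x=(z,y,t)\in\RR\times\RR^n\times\RR$, and for $v\in\RR^n$,
\[
L_vx:=\left(z+v\cdot y+\tfrac12|v|^2t,\ y+tv,\ t\right).
\]
With diagonal matrices acting on these three blocks,
\begin{equation}\label{lorentz}
L_vL_w=L_{v+w},\qquad\diag(K,1,K^{-1})L_{v/K}=L_v\diag(K,1,K^{-1}).
\end{equation}
The notation $X\lessapprox Y$ means $X\leq C_\epsilon R^\epsilon Y$ for all $\epsilon>0$. For a point $\xi$ and a scale exponent $s$, let $\xi_s$ be the dyadic cube of side $\sim R^{-s}$ containing $\xi$. Coordinates are superscripts; for example $y^{>j}=(y^{j+1},\dotsc,y^n)$.

Random variables come in sequences indexed by $R\to\infty$, and take $R^{O(1)}$ values. Call $X$ \emph{uniform} with exponent $\HH(X)$ if it takes at most $R^{\HH(X)+o(1)}$ values, each with probability at most $R^{-\HH(X)+o(1)}$. The following facts will be used without comment.
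\begin{itemize}
\item Uniformity and exponents survive conditioning on an event of probability $R^{-o(1)}$. By dyadic pigeonholing and a diagonal argument, any countable family becomes uniform after one such conditioning and passage to a subsequence. All variables considered may therefore be assumed uniform (real scale exponents are approximated by rational ones).
\item $\HH(X)$ is the limit of the Shannon entropy of $X$ divided by $\log R$. Hence $\HH(X\mid Y):=\HH(X,Y)-\HH(Y)$ obeys the usual entropy inequalities. It vanishes if $Y$ determines $X$ up to $R^{o(1)}$ possibilities. Variables will be called \emph{independent} if $\HH$ is additive on them.
\item By Markov's inequality, outside a set of values of $Y$ of probability $o(1)$, conditioning on the value of $Y$ makes $X$ uniform with exponent $\HH(X\mid Y)$, and multiplies the probability of a given event by at most $R^{o(1)}$. This can be arranged for countably many variables and events at once, and will be called \emph{fixing} $Y$.
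\end{itemize}

\section{Multiscale wave packet decomposition for the cone}\label{packets}
After a finite partition of the cone and linear changes of variables, the extension operator takes the form
\[
Ef(x)=\int_{[0,1)^n}\int_1^2e^{2\pi ir(z+v\cdot y+|v|^2t/2)}f(r,v)\,dr\,dv.
\]
Let $\gamma_d(\alpha)$ be the infimum of those $\gamma\geq0$ for which
\begin{equation}\label{gamma}
\int|Ef|^2\,d\mu\lesssim R^\gamma\|f\|_2^2
\end{equation}
for all $R\geq1$ and all $\mu$ on $B(0,R)$ with $c_\alpha(\mu)\leq1$.

Fix a Schwartz function $\phi$, with $\widehat\phi$ compactly supported in the slab where the first coordinate lies in $[1/2,3]$, and a small $c_0>0$, such that
\[
Eh=\sum_{u\in c_0\mathbb Z^{d+1}}Eh(u)\phi(\cdot-u)\quad\text{for every $h$.}
\]
Let $K$ be a power of 2. For a dyadic cube $\tau\subseteq[0,1)^n$ with side $K^{-j}$ and corner $v(\tau)$, put $\mathcal L_\tau=\diag(1,K^{-j},K^{-2j})L_{v(\tau)}$. By \eqref{lorentz},
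\[
E(f1_\tau)=K^{-jn/2}(Eh_\tau)\circ\mathcal L_\tau,\quad\text{where }\|h_\tau\|_2=\|f1_\tau\|_2.
\]
A \emph{packet of level $j$} is a pair $P=(\tau,u)$ with $u\in c_0\mathbb Z^{d+1}$. Set
\[
x(P)=\mathcal L_\tau^{-1}u,\qquad\phi_P(x)=\phi(\mathcal L_\tau x-u),\qquad c(P)=Eh_\tau(u).
\]
The coefficients at consecutive levels satisfy $c=Tc$, where
\[
Te(P):=K^{-n/2}\sum_{P'}e(P')\phi_{P'}(x(P)),
\]
and the sum is over the packets $P'=(\tau',u')$ of level $j+1$ with $\tau'\subseteq\tau$. A cube is said to be \emph{near} a set if their distance is at most the side length of the cube.

\begin{theorem}[{\cite[Theorem~1.2]{bd}}]\label{decoupling}
Let $k\geq1$ and $p=\frac{2(k+2)}k$. If the functions $H_\tau$ on $\RR^{k+2}$ have Fourier supports in the $K^{-2}$-neighbourhoods of disjoint sectors of $\Gamma^{k+1}$ of aperture $K^{-1}$, then $\|\sum H_\tau\|_p\leq C_\epsilon K^\epsilon(\sum\|H_\tau\|_p^2)^{1/2}$ for every $\epsilon>0$.
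\end{theorem}

\begin{lemma}\label{step}
Fix $\tau$ of level $j$, and let $e$ be a finitely supported function on the packets of level $j+1$ with $\tau'\subseteq\tau$.
\begin{enumerate}
\item The sum of $|Te(P)|^2$, over those $P$ for which $x(P)$ has a given $t$-coordinate, is $\lesssim\|e\|_2^2$.
\item Let $0\leq k\leq n$ and $p=\frac{2(k+2)}k\in(2,\infty]$. If $e$ involves at most $D_0$ cubes $\tau'$, each near one of $D$ given affine $k$-planes, then
\[
\|Te\|_p\leq C_\epsilon K^{\epsilon-\frac n2+\frac{n+2}p}D^{\frac12}D_0^{\frac12-\frac1p}\|e\|_p.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Rescale to $j=0$, and let $H_{\tau'}$ be the sum of $e(P')\phi_{P'}$ over the packets with cube $\tau'$. Its Fourier support lies within $O(K^{-2})$ of the sector
\[
\{r(1,v,|v|^2/2):r\sim1,\ |v-v(\tau')|\lesssim K^{-1}\}.
\]
These sets are bounded, so lattice sums of $|\sum H_{\tau'}|^p$ are controlled by the corresponding integrals. At a fixed $t$ the Fourier supports in $(z,y)$ have bounded overlap, and $\|H_{\tau'}(\cdot,t)\|_2^2\lesssim K^n\|e1_{\tau'}\|_2^2$. This gives (1).

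For (2), first consider the cubes near one plane. If $k=0$ there are $O(1)$ of them. Otherwise, use \eqref{lorentz} and a rotation to move the plane to $\RR^k\times\{0\}$. For each fixed $y^{>k}$ the Fourier supports in the other variables lie within $O(K^{-2})$ of boundedly overlapping sectors of a cone in $\RR^{k+2}$. Theorem~\ref{decoupling} and Minkowski's inequality therefore decouple these cubes in $L^p$. Summing over the planes by Cauchy--Schwarz,
\[
\Big\|\sum H_{\tau'}\Big\|_p\leq C_\epsilon K^\epsilon D^{1/2}\Big(\sum\|H_{\tau'}\|_p^2\Big)^{1/2}.
\]
Now use H\"older's inequality and $\|H_{\tau'}\|_p\lesssim K^{(n+2)/p}\|e1_{\tau'}\|_p$.
\end{proof}

Let $\mathcal A$ be the convex cone
\[
\mathcal A=\{(\theta,a,b,\ell)\in[0,\infty)^4:\theta\geq b-a,\ \theta\geq\ell-b\}.
\]
For $p=(\theta,a,b,\ell)\in\mathcal A$, the \emph{cell} $C(p)$ of a pair $(x,v)$ consists of the cube $\tau=v_\theta$ together with the dyadic box of dimensions $\sim R^a\times R^b\times\dotsm\times R^b\times R^\ell$ containing $L_{v(\tau)}x$. Such a box is distorted only by a bounded factor under $L_w$ when $|w|\lesssim R^{-\theta}$. Consequently, up to $O(1)$ possibilities, a cell determines every coarser cell (smaller $\theta$, larger $a,b,\ell$), and two cells determine the cell which has the finer of the two values of each parameter.

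\begin{proposition}\label{profile}
Let $0\leq\gamma<\gamma_d(\alpha)$. There exist a sequence of random pairs $(x,v)$ whose cells are uniform, a Lipschitz function $G$ on $[0,1]$, and nondecreasing Lipschitz functions $M_0,\dotsc,M_n$ on $[0,\infty)$ vanishing at $0$, such that the following hold with $g=G'$, $m_k=M_k'$ and
\[
F(p):=G(0)+\HH(x)+M_0(\theta)-\HH(C(p)),\qquad p\in\mathcal A.
\]
\begin{enumerate}
\item $G(1)\geq\gamma$, $G(0)=F(0)$, and $F(0,r,r,r)\leq\alpha r$ for $r\geq0$.
\item $m_n=0$ and $m_0\leq m_k+k$. If $\theta<\theta'$ and $\Pi$ is an affine $k$-plane depending on $(x,v_\theta)$, then
\[
\Pr\big(\dist(v,\Pi)\leq R^{-\theta'}\big)\leq R^{M_k(\theta)-M_k(\theta')+o(1)}.
\]
\item $F(p)-G(\ell)$ is nondecreasing in $\ell$ where $a>0$ and $2\theta<\ell<\min(2b,1)$.
\item If $F_0(\theta)=F(\theta,0,\theta,2\theta)$, then for each $k$ and a.e.~$\theta\in[0,1/2]$,
\[
2g(2\theta)\leq m_k(\theta)+\frac2{k+2}\left(F_0'(\theta)-n+k\right).
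\]
\item $F$ is Lipschitz, with $0\leq F_a,F_\ell\leq1$, $0\leq F_b\leq n$ and $F_\theta\leq0$. As distributions in the interior of $\mathcal A$,
\[
F_{ab},F_{a\ell},F_{b\ell}\geq0\quad\text{and}\quad F_{\theta a},F_{\theta b},F_{\theta\ell}\leq0.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Fix a large integer $N$. Multiplicative constants and powers of $\log R$ may depend on $N$, but constants in the exponents of $K$ and $R$ will not. For arbitrarily large $R=K^{2N}$ there are $\mu$ as in \eqref{gamma} and $f$ with $\|f\|_2=1$ such that $\int|Ef|^2d\mu\geq R^\gamma$. This integral is $\lesssim\sum|c(P)|^2\int|\phi_P|\,d\mu$, summed over level $0$. By pigeonholing the weights, there are $w>0$ and a set $\mathbb P_0$ of packets centred in $B(0,2R)$ such that
\begin{equation}\label{start}
w\sum_{P\in\mathbb P_0}|c(P)|^2\gtrapprox R^\gamma,\qquad w\,\#\{P\in\mathbb P_0:x(P)\in B(x,r)\}\lesssim r^\alpha\quad(r\geq1).
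\end{equation}

The first step is to make $T$ block diagonal. For each $\tau$ of level $j<N$, divide the $u$-space into cubes of side $K^{2+1/N}$. Colour them with $O(1)$ colours so that cubes of the same colour are $3K^{2+1/N}$-separated. By the triangle inequality it suffices to keep one colour at each level. A \emph{block} $Q$ is a pair consisting of $\tau$ and a cube of that colour. Its \emph{outputs} are the packets $(\tau,u)$ with $u$ in the cube. Its \emph{inputs} are the packets $P'$ of level $j+1$ with $\tau'\subseteq\tau$ and $\mathcal L_\tau x(P')$ within $K^{2+1/N}$ of the cube. Distinct blocks have disjoint inputs. Let $\widetilde T$ retain only the entries of $T$ joining an input and an output of the same block. Since $|\mathcal L_{\tau'}x|\gtrsim K^{-2}|\mathcal L_\tau x|$ and $|c|\lesssim1$, replacing $T$ by $\widetilde T$ causes errors smaller than any power of $R$.

A \emph{system} is a choice of finite sets $\mathbb P_0,\dotsc,\mathbb P_N$ of packets at each level, the first being contained in the set in \eqref{start}. Put
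\[
e_N=c1_{\mathbb P_N},\qquad e_j=1_{\mathbb P_j}\widetilde Te_{j+1},
\]
and call $\|e_0\|_2$ the \emph{value} of the system. A \emph{path} is a sequence of packets $P_j\in\mathbb P_j$ such that $P_j$ is an output and $P_{j+1}$ an input of a common block $Q_j$. Write $\tau_j$ for the cube of $P_j$, and $t(P_j)$ for the $t$-coordinate of $x(P_j)$. There are $R^{O(1)}$ paths in total. Among systems with at least one path, choose one maximising
\[
\|e_0\|_2\cdot(\text{number of paths})^{-1/N},
\]
and delete the packets lying on no path. Then $w\|e_0\|_2^2\geq R^{\gamma-O(1/N)}$. Let $\Pr$ be the uniform probability on its paths. Given $P_0,\dotsc,P_j$, the law of $P_{j+1}$ depends only on $Q_j$. By maximality,
\begin{equation}\label{retain}
\text{a subsystem with value $\geq\lambda\|e_0\|_2$ contains a fraction $\geq\lambda^N$ of the paths.}
\end{equation}

The value is subadditive under splitting any one level, so the following three pigeonholings lose only a power of $\log R$. First, retain only packets for which
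\[
\Pr(P_j)\sim N_j^{-1},\qquad\Pr(t(P_j)\mid Q_j)\sim\sigma_j^{-1},\qquad\Pr(\tau_{j+1}\mid Q_j)\sim D_{j,0}^{-1},
\]
for suitable dyadic numbers $N_j,\sigma_j,D_{j,0}$. Second, for each block and each $0<k<n$, partition the $\lesssim D_{j,0}$ remaining cubes $\tau_{j+1}$ by repeatedly removing a largest group near a single $k$-plane. Retain the groups of one dyadic size $r_{j,k}\lesssim K^k$, and put $D_{j,k}=D_{j,0}/r_{j,k}$ and $D_{j,n}=1$. In each block the retained cubes are near $\lesssim D_{j,k}$ planes, and $\lesssim r_{j,k}$ of them are near any one plane. Hence, for all $0\leq k\leq n$ and every $k$-plane $\Pi$,
\begin{equation}\label{plane}
\Pr(P_{j+1}\text{ is retained and }\tau_{j+1}\text{ is near }\Pi\mid P_0,\dotsc,P_j)\lesssim D_{j,k}^{-1}.
\end{equation}
Third, for $j=N,\dotsc,0$ in turn, discard negligible values and restrict $\mathbb P_j$ to a set on which $|e_j|$ is dyadically constant.

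From now on $\mathbb P_j$ and $e_j$ refer to the resulting subsystem. By \eqref{retain} its paths have probability at least a negative power of $\log R$. Therefore $\#\mathbb P_j\approx N_j$ and $D_{j,0}\lessapprox K^n$. Applying Lemma~\ref{step} in each block, and using $\|e_j\|_p\approx N_j^{1/p-1/2}\|e_j\|_2$, gives
\begin{equation}\label{growth}
\frac{\|e_j\|_2^2}{\|e_{j+1}\|_2^2}\lessapprox\min\left\{\sigma_j,\ \min_{0\leq k\leq n}D_{j,k}\left(\frac{N_jD_{j,0}}{N_{j+1}K^{n-k}}\right)^{\frac2{k+2}}\right\}.
\end{equation}
Let $G$ be piecewise linear, with $G(0)=\log_Rw$ and with increment on $[\frac jN,\frac{j+1}N]$ equal to $\log_R$ of the right side of \eqref{growth}. Let $M_k$ have increment $\log_RD_{j,k}$ on $[\frac j{2N},\frac{j+1}{2N}]$, and be constant after $1/2$. Consecutive packets on a path determine each other up to $K^{O(1)}$ possibilities, so $N_j/N_{j+1}=K^{O(1)}$, and these functions are uniformly Lipschitz.

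Let $x=(z,y,t)=x(P_0)$ and $v=v(\tau_N)$. The maps $\mathcal L_{\tau_j}\mathcal L_{\tau_i}^{-1}$ are bounded for $i\leq j$, so along any path
\begin{equation}\label{location}
|\mathcal L_{\tau_j}(x-x(P_j))|\lesssim K^3,\qquad|t-t(P_j)|\lesssim K^{2j+1/N}.
\end{equation}
In particular $\mathbb P_N$ involves $O(K)$ times, and Plancherel's theorem gives $\|e_N\|_2^2\lesssim K$. Thus $G(1)\geq\gamma-O(1/N)$.

Condition on the retained paths. Then condition further so that each cell with parameters in $\frac1{2N}\mathbb Z\cap[0,N]$ has dyadically constant probability. The total cost is a power of $\log R$. Take $K$ sufficiently large for each $N$, let $N\to\infty$, and pass to a subsequence along which $G$, the $M_k$ and the normalised entropies converge.

Part (1) now follows from \eqref{start}, and (2) follows by iterating \eqref{plane}. By \eqref{location}, $P_j$ and the cell $C(\theta,0,\theta,2\theta)$ with $\theta=\frac j{2N}$ determine each other up to $K^{O(1)}$ possibilities. So $F_0(\theta)$ is the limit of $\log_R(wN_0N_j^{-1}\prod_{i<j}D_{i,0})$. Summing the increments of $G$ over an interval, taking the limit and differentiating gives (4).

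For (3), let $C_j=C(\theta,a,b,j/N)$, with parameters in a compact part of the stated region. For large $N$, \eqref{location} shows that $Q_j$ determines $C_{j+1}$, and that $C_j$ determines $t(P_j)$, each up to $K^{O(1/N)}$ possibilities. The conditioned measure has relative entropy $O_N(\log\log R)$ with respect to $\Pr$. Its Shannon entropy $H$ therefore satisfies
\[
\log\sigma_j-O_N(\log\log R)\leq H(t(P_j)\mid Q_j)\leq H(C_j)-H(C_{j+1})+O(N^{-1}\log K).
\]
Summing in $j$ proves (3).

In (5), the inequality $F_\theta\leq0$ follows from the case $k=0$ of (2). The other first order bounds come from counting the cells inside a coarser cell. The second order inequalities are the submodularity of entropy.
\end{proof}

\section{Projection inequalities}\label{projections}
A family of $\delta$-squares is a $(\delta,s,C)$-set if each ball of radius $r\geq\delta$ meets at most a fraction $Cr^s$ of them. The same term is used for $\delta$-tubes, identified with squares in the slope-intercept plane.

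\begin{theorem}[{\cite[Theorem~4.1]{rw}}]\label{furstenberg}
Given $\kappa\in(0,1]$, $D\in(0,2]$ and $\epsilon>0$, there is $\eta>0$ such that the following holds for small $\delta$. Suppose that each square of a nonempty $(\delta,D,\delta^{-\eta})$-set in $[0,1]^2$ is assigned a $(\delta,\kappa,\delta^{-\eta})$-set of $M$ dyadic $\delta$-tubes meeting it. Then the total number of distinct tubes is $\gtrsim M\delta^{\epsilon-\min\{D,(D+\kappa)/2,1\}}$.
\end{theorem}

\begin{lemma}\label{planar}
Let $\xi\in\RR^2$ and $u\in\RR$ be bounded random variables with $\xi_1$ and $u_1$ independent. Suppose that $\HH(\xi_s)=Ds$ and $\HH(u_s)=\kappa s$ for $0\leq s\leq1$, where $D,\kappa>0$. Then
\[
\HH\big((\xi^1+u\xi^2)_1\mid u_1\big)\geq\min\{D,(D+\kappa)/2,1\}.
\]
\end{lemma}

\begin{proof}
Let $\delta\sim R^{-1}$ and let $\eta>0$ be small. Discard the pairs $(\xi_1,u_1)$ of probability less than $\delta^{D+\kappa+\eta}$, and then the squares $\xi_1$ with fewer than $M=\lceil\delta^{\eta-\kappa}\rceil$ remaining partners. This removes probability $o(1)$. The variables $\xi_s$ and $(\xi_1,u_s)$ are uniform with exponents $Ds$ and $D+\kappa s$. Hence the remaining squares form a $(\delta,D,\delta^{-O(\eta)})$-set, and any $M$ partners of a square give a $(\delta,\kappa,\delta^{-O(\eta)})$-set of tubes through it. Each tube is determined up to $O(1)$ possibilities by $(u_1,(\xi^1+u\xi^2)_1)$. Apply Theorem~\ref{furstenberg} after a fixed affine normalisation.
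\end{proof}

A \emph{model} with parameters $A,B,S,m^*,m_0,\dotsc,m_n\geq0$ is a sequence of random pairs $(x,v)$, with values in bounded $R^{-1}$-separated subsets of $\RR^{d+1}$ and $\RR^n$, satisfying the following conditions. Here $(Z,Y,t)=L_vx$, and all scale exponents lie in $[0,1]$.
\begin{enumerate}
\item[(M1)] $x$ and $v$ are independent, and $\HH(v_s)=m^*s$.
\item[(M2)] $\HH(Z_r,Y_s,t_u\mid v)=Ar+Bs+Su$.
\item[(M3)] If $s<s'$ and $\Pi$ is an affine $k$-plane depending on $(x,v_s)$, then $\dist(v,\Pi)\leq R^{-s'}$ with probability at most $R^{-m_k(s'-s)+o(1)}$.
\end{enumerate}
Thus $S$ is the dimension of $x$ along a typical light ray, and $A$ is the dimension of its projection along a typical null hyperplane. By (M2), the variables $Z_1,Y_1,t_1$ are independent given $v$.

\begin{proposition}\label{flag}
For any model there are an integer $k\in[0,n]$ with $m_k=0$, numbers $\kappa_1,\dotsc,\kappa_k\in[0,1]$ with sum $m^*$, and $B^*\in[B-n+k,B]$, such that
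\[
S>0\implies B^*\geq\sum_{j=1}^k\min(1,S+\kappa_j),\qquad A<1\implies B^*\leq\sum_{j=1}^k(A-\kappa_j)_+.
\]
\end{proposition}

\begin{proof}
For a set $J$ of coordinates and $s\leq s'$, define
\[
\varphi_J(s,s')=\HH(Y^J_{s'}\mid Y_s,v)=\HH(y^J_{s'}\mid y_s,t_1),\qquad\psi_J(s,s')=\HH(v^J_{s'}\mid v_s).
\]
The two expressions for $\varphi_J$ agree by (M1) and (M2). By the chain rule, $\varphi_J$ and $\psi_J$ are superadditive functions of the interval $[s,s']$.

Models can be rescaled as follows. Let $0\leq\sigma\leq s$ and $0<\eta\leq1-s-\sigma$. Let $u$ be the corner of $v_\sigma$, and write $L_ux=(z',y',t)$. Fix $(v_\sigma,z'_{s+\sigma},y'_s,t_{s-\sigma})$, map this cube and this box affinely onto unit cubes, round to resolution $R^{-\eta}$, and replace $R$ by $R^\eta$. The variable that was fixed is a function of $(x,v_\sigma)$, so (M1) and (M3) persist. Given $v$ it is equivalent to $(Z_{s+\sigma},Y_s,t_{s-\sigma})$, and by \eqref{lorentz} the new $Z,Y,t$ are dilated translates of the old ones. So (M2) persists too. By independence, the new $\varphi_J$ and $\psi_J$ are the rescaled restrictions of the old ones to $[s,s+\eta]$ and $[\sigma,\sigma+\eta]$ respectively.

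This allows any one of these functions, say $\varphi$, to be made linear, meaning a multiple of $s'-s$. Let $\lambda$ be the infimum of $\varphi(I)/|I|$ over intervals $I\subseteq[0,1/2]$, and choose $I$ with ratio less than $\lambda+\epsilon$. Superadditivity gives
\[
\lambda|I'|\leq\varphi(I')\leq\lambda|I'|+\epsilon|I|\quad\text{for all intervals }I'\subseteq I.
\]
Rescale to $I$, taking $\sigma=s$, and let $\epsilon\to0$ along a diagonal sequence. The parameters of the model are unchanged. Functions that were already linear remain so, and any linear inequality between the $\varphi_J(I)$ and $|I|$ that held for all $I$ still holds.

The coordinates will now be chosen one at a time. Suppose that $\varphi_{>i},\varphi_{\leq i},\psi_{>i}$ are linear for all $i<j$; this holds when $j=1$. If $\psi_{\geq j}=0$, stop and put $k=j-1$. In this case $v$ lies within $O(R^{-1})$ of some $k$-plane with probability $R^{-o(1)}$, so $m_k=0$ by (M3).

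Otherwise, discard the values of $x$ of atypically small probability, and draw two further samples $v',v''$ from the conditional law of $v$ given $x$. Each value of $(x,v,v',v'')$ has probability at most $R^{-\HH(x)-3m^*+o(1)}$, so these four variables are independent. Moreover, (M3) holds even if $\Pi$ also depends on $v',v''$. Since $\psi_{\geq j}$ is linear and nonzero, $w=v'-v''$ satisfies $|w^{\geq j}|\geq R^{-o(1)}$ with probability $1-o(1)$. Fix $(v',v'')$, and rotate the coordinates $j,\dotsc,n$ so that $w^{>j}=0$. The pair $(x,v)$ is still a model, and the functions already made linear are unchanged. Both $(Z',Y',t)=L_{v'}x$ and $(Z'',Y'',t)=L_{v''}x$ satisfy (M2) without conditioning. Since $Y'=Y''+tw$,
\begin{equation}\label{rayline}
\begin{split}
(\varphi_{\geq j}-\varphi_{>j})(s,s')&=\HH\big((Y')^j_{s'}\mid(Y')^{>j}_{s'},Y'_s\big)\\
&\geq\HH\big((Y')^j_{s'}\mid Y''_1,t_s\big)=\HH(t_{s'}\mid Y''_1,t_s)=S(s'-s).
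\end{split}
\end{equation}
Since $Z'-Z''-w\cdot y$ is a constant multiple of $t$, and $Z''_1$ is independent of $(y_1,t_1)$,
\begin{equation}\label{slabline}
\begin{split}
(\varphi_{\leq j}-\varphi_{<j})(s,s')&=\HH(y^j_{s'}\mid y^{<j}_{s'},y_s,t_1,Z''_1)\\
&=\HH(Z'_{s'}\mid y^{<j}_{s'},y_s,t_1,Z''_1)\leq\HH(Z'_{s'}\mid Z'_s)=A(s'-s).
\end{split}
\end{equation}
Make $\varphi_{>j},\varphi_{\leq j},\psi_{>j}$ linear, and continue with $j+1$.

When the process stops, let $B_j,B_j^*,\kappa_j$ be the slopes of $\varphi_{\geq j}-\varphi_{>j}$, $\varphi_{\leq j}-\varphi_{<j}$ and $\psi_{\geq j}-\psi_{>j}$, for $1\leq j\leq k$. Then $\sum\kappa_j=m^*$, and
\[
B\geq B^*:=\sum B_j^*=\HH(Y_1^{\leq k}\mid v)\geq\HH(Y_1^{\leq k}\mid Y_1^{>k},v)=\sum B_j\geq B-(n-k).
\]
It remains to show that $B_j\geq\min(1,S+\kappa_j)$ if $S>0$, and that $B_j^*\leq(A-\kappa_j)_+$ if $A<1$. When $\kappa_j=0$ these are \eqref{rayline} and \eqref{slabline}, so let $\kappa_j>0$.

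The quantity $\HH(Y_1^{>j}\mid Y_s^{\geq j},v)$ lies between $\varphi_{>j}(s,1)$ and $\varphi_{>j}(0,1)-\varphi_{>j}(0,s)$, which are equal. The chain rule then gives the first of the following identities, and the other two are proved in the same way:
\begin{equation}\label{slices}
\HH(Y^j_s\mid Y_1^{>j},v)=B_js,\quad\HH(Y^j_s\mid Y_1^{<j},v)=B_j^*s,\quad\HH(v^j_s\mid v_1^{>j})=\kappa_js.
\end{equation}
Lemma~\ref{planar} will be applied twice with $u=v^j$, after fixing a variable $\Omega$ which contains $v_1^{>j}$ and is determined by $(x,v_1^{>j})$ up to $O(1)$ possibilities. For such $\Omega$, the variables $x$ and $v$ remain independent and $\HH(u_s\mid\Omega)=\kappa_js$. In particular, entropies of functions of $x$ given $\Omega$ are unaffected by also conditioning on $v$.

Suppose that $S>0$. Take $\Omega=(v_1^{>j},Y_1^{>j})$ and $\xi=(y^j,t)$, so that $\xi^1+u\xi^2=Y^j$. By (M2) and \eqref{slices}, $\HH(\xi_s\mid\Omega)=(B_j+S)s$ and $\HH(Y_1^j\mid\Omega,u_1)=B_j$. Hence
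\[
B_j\geq\min\{B_j+S,(B_j+S+\kappa_j)/2,1\},
\]
which forces $B_j\geq\min(1,S+\kappa_j)$.

Suppose that $A<1$ and $B_j^*>0$. Take $\Omega=(v_1^{>j},t_1,y_1^{<j})$ and $\xi=(z+v^{>j}\cdot y^{>j},y^j)$. Given $\Omega$ and $v$, the difference between $\xi^1+u\xi^2$ and $Z$ is known to within $O(R^{-1})$. Thus $\HH(\xi_s\mid\Omega)=(A+B_j^*)s$, and
\[
A\geq\min\{A+B_j^*,(A+B_j^*+\kappa_j)/2,1\}.
\]
This forces $B_j^*\leq A-\kappa_j$.
\end{proof}

\section{Differential inequalities}\label{differential}
Fix the objects given by Proposition~\ref{profile}, and put
\[
m=m_0,\qquad k(\theta)=\min\{k:m_k(\theta)=0\}.
\]
Then $m\leq k$. The boxes which are Lorentz images of cubes correspond to the triangle
\[
\Delta=\{(\theta,b):0\leq\theta\leq b\leq1-\theta\},\qquad a=b-\theta,\quad\ell=b+\theta,
\]
which will be regarded as a subset of $\mathcal A$. Call an interior point of $\Delta$ \emph{good} if $F$ is differentiable there as a function on $\mathcal A$, $G$ is differentiable at $\ell$, and every $M_k$ is differentiable at $\theta$. At good points write
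\[
A=F_a,\qquad B=F_b,\qquad S=F_\ell.
\]
Let $F^i(p)=\int F(p+u/i)\psi(u)\,du$, where $\psi$ is a smooth probability density compactly supported in the interior of $\mathcal A$. These functions are smooth on $\mathcal A$ and satisfy the inequalities of Proposition~\ref{profile}(5). They converge uniformly to $F$, and their gradients converge to that of $F$ at every good point.

\begin{proposition}\label{local}
Almost every point of $\Delta$ is good. At a good point $S\geq g(\ell)$, and with $m=m(\theta)$ and $k=k(\theta)$,
\begin{align}
S>0&\implies B\geq kS+\max\{m(1-S),\min(m,1-S)\},\label{L1}\\
A<1&\implies n-B\geq k(1-A)+mA,\label{L2}\\
S>0,\ A<1,\ m>0&\implies m<n/2\ \text{ and }\ A-S\geq m/(n-m).\label{L3}
\end{align}
In particular, $A\geq S$ whenever $m>0$.
\end{proposition}

\begin{proof}
Along a subsequence, the restrictions of $F^i_\ell$ and $F^i_\theta$ to $\Delta$ have weak* limits $\overline S$ and $\overline I$. By Rademacher's theorem it suffices to prove differentiability at a common Lebesgue point $p$ of these at which $F|_\Delta$ is differentiable. Let $q\in\mathcal A$ with $|q-p|\leq\eta$. By the signs of the mixed derivatives, $F^i_\ell(q)$ lies between the values of $F^i_\ell$ at the two points of $\Delta$ with $\ell=\ell(q)$ and $\theta=\theta(p)\pm u$, for any $u\in[2\eta,3\eta]$. Average in $u$ and let $i\to\infty$. It follows that the mean of $|F_\ell-\overline S(p)|$ over $\mathcal A\cap B(p,\eta)$ tends to zero with $\eta$. The same holds for $|F_\theta-\overline I(p)|$, using the points with $\theta=\theta(q)$ and $b=b(p)\pm u$.

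Every limit of the functions $(F(p+\eta\,\cdot)-F(p))/\eta$ therefore has these constant derivatives in $\ell$ and $\theta$, and agrees with the differential of $F|_\Delta$ on the plane of $\Delta$. Each slice of its domain on which $a,b$ are constant is convex, and meets that plane at $\theta=b-a$, $\ell=2b-a$. So the limit is unique and linear, as required.

Now let $p$ be good. Proposition~\ref{profile}(3) gives $S\geq g(\ell)$. Fix the cell $C(p)$, map its cube and box affinely onto unit cubes, round to resolution $R^{-\eta}$, and replace $R$ by $R^\eta$. By \eqref{lorentz}, the new variables $v_s$, $x$ and $(v,Z_r,Y_s,t_u)$ are equivalent to the old cells with parameters
\[
p+\eta(s,0,0,0),\qquad p-\eta(0,1,1,1),\qquad p+\eta(1,-r,-s,-u),
\]
all of which lie in $\mathcal A$. Letting $\eta\to0$ along a diagonal sequence produces a model with parameters $A,B,S$, $m^*=m-F_\theta\geq m$ and $m_0(\theta),\dotsc,m_n(\theta)$.

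Proposition~\ref{flag} supplies an integer $k^*\geq k$ and numbers $\kappa_j,B^*$. Since
\[
\min(1,S+\kappa_j)=S+\min(1-S,\kappa_j)\geq S+\kappa_j(1-S),
\]
and $\sum\min(1-S,\kappa_j)\geq\min(1-S,m^*)$, it implies \eqref{L1}. Since $(A-\kappa_j)_+\leq(1-\kappa_j)A$ and $n-B\geq k^*-B^*$, it implies \eqref{L2}. If both $S>0$ and $A<1$, then
\[
m^*+(k^*-m^*)S\leq B^*\leq(k^*-m^*)A.
\]
Together with $A-S<1$, this gives \eqref{L3}.
\end{proof}

The derivative $F_\theta$ measures the dependence between position and direction. The next lemma removes it.

\begin{lemma}\label{fill}
There are uniformly bounded smooth functions $W^i\geq F^i$ on $\Delta$, equal to $F^i$ when $\theta=0$, such that
\begin{equation}\label{dW}
dW^i=A^i\,da+B^i\,db+S^i\,d\ell,
\end{equation}
with smooth coefficients satisfying the following.
\begin{enumerate}
\item $A^i\geq0$, $0\leq B^i\leq n$ and $0\leq S^i\leq1$.
\item At good points, $\liminf A^i\geq A$, $B^i\to B$ and $S^i\to S$.
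\item As $\theta$ increases, $A^i$ is nondecreasing along each line of constant $a$, and $S^i$ is nonincreasing along each line of constant $\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $B^i=F^i_b$, $S^i=F^i_\ell$, and
\[
W^i=F^i-\int_0^\theta F^i_\theta,\qquad A^i=F^i_a-\int_0^\theta\left(F^i_{\theta a}+F^i_{\theta b}+F^i_{\theta\ell}\right),
\]
where both integrals are in $\theta$ along the line of constant $a$ in $\Delta$. In the coordinates $(a,\theta)$ the derivatives of $W^i$ are $A^i+B^i+S^i$ and $B^i+2S^i$, which is \eqref{dW}. Parts (1) and (2) follow from $A^i\geq F^i_a$. The two derivatives in (3) are
\[
F^i_{ab}+2F^i_{a\ell}-F^i_{\theta b}-F^i_{\theta\ell}\geq0\quad\text{and}\quad F^i_{\theta\ell}-2F^i_{a\ell}-F^i_{b\ell}\leq0.\qedhere
\]
\end{proof}

\section{Fractal Strichartz inequalities}\label{weighted}
By Proposition~\ref{profile}(1), any non-negative upper bound for $G(1)$ is an upper bound for $\gamma_d(\alpha)$. Two such bounds will be proved.

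\begin{theorem}\label{low}
For $d\geq2$ and $0<\alpha\leq d+1$,
\[
\gamma_d(\alpha)\leq\max\left\{0,\ \frac{\alpha+2-d}2,\ \alpha-\frac{d+1}2\right\}.
\]
\end{theorem}

\begin{proof}
Let $n'=\max(n,4)$, fix $\lambda>\max\{n'/2-1,\alpha-2,n-\alpha\}$, and let $\eta>0$ be small. Put
\[
V=W^i+M_0(\theta)-\lambda\theta-\alpha b.
\]
In the coordinates $(a,\ell)$ the triangle is $0\leq a\leq\ell\leq1$, and
\[
2V_a=2A^i+B^i-m+\lambda-\alpha,\qquad2V_\ell=B^i+2S^i+m-\lambda-\alpha.
\]
Let $\chi$ and $\chi'$ be the indicator functions of $\{A^i<1-\eta\}$ and $\{S^i>\eta\}$. The claim is that at each good point, for all large $i$,
\begin{equation}\label{transport}
\chi'V_a-\chi V_\ell\geq0.
\end{equation}
For large $i$, $\chi=1$ implies $A<1$, and $\chi'=1$ implies $S>0$. There are three cases to check.

If only $\chi'$ is nonzero, then $A^i\geq1-\eta$, and $B\geq m$ by \eqref{L1}. So $V_a>0$, as $\lambda>\alpha-2$.

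If only $\chi$ is nonzero, then $S^i\leq\eta$, and $B+m\leq n$ by \eqref{L2}. So $V_\ell<0$, as $\lambda>n-\alpha$.

If both are nonzero, the left side of \eqref{transport} is $A^i-S^i-m+\lambda$, and it suffices to show that $A-S\geq m+1-n'/2$. This is trivial if $m=0$. Otherwise \eqref{L3} and convexity give
\[
A-S\geq\frac m{n'-m}\geq1+\frac4{n'}\left(m-\frac{n'}2\right)\geq1+m-\frac{n'}2.
\]
This proves \eqref{transport}.

Let $U=(V-\eta)_+$. By Proposition~\ref{profile}(1), $U$ vanishes on the side $a=\ell$ for large $i$. The left side of \eqref{transport} is uniformly bounded below, so for any $a_0>0$ dominated convergence gives
\[
\iint_{a_0\leq a\leq\ell\leq1}(\chi'U_a-\chi U_\ell)\,da\,d\ell\geq-o(1).
\]
By Lemma~\ref{fill}(3), on each line of constant $a$ the set $\{\chi=1\}$ is empty or an interval starting at $\ell=a$. Hence $\int\chi U_\ell\,d\ell\geq0$. On each line of constant $\ell$ the set $\{\chi'=1\}$ is empty or an interval ending at $a=\ell$. Hence $\int\chi'U_a\,da\leq-(\chi'U)(a_0,\ell)$. It follows that
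\[
\int_{a_0}^1(\chi'U)(a_0,\ell)\,d\ell\to0\quad\text{as }i\to\infty.
\]
Choose $a_0$ so that almost every point with $a=a_0$ is good, and recall that $S\geq g$ and $W^i\geq F^i$. Letting $a_0$ and $\eta$ tend to zero along sequences shows that
\[
F_0(\ell/2)+M_0(\ell/2)\leq(\lambda+\alpha)\ell/2\quad\text{for a.e.~$\ell$ with $g(\ell)>0$.}
\]
By the case $k=0$ of Proposition~\ref{profile}(4), the left side is at least $G(\ell)+n\ell/2$. Put $\gamma'=(\alpha+\lambda-n)/2>0$. Then $g\leq0$ almost everywhere on the set where $G(\ell)>\gamma'\ell$. So $(G(\ell)-\gamma'\ell)_+$ is nonincreasing, and it vanishes at $0$. Thus $G(1)\leq\gamma'$, and the theorem follows by taking the infimum over $\lambda$.
\end{proof}

For larger $\alpha$ it is necessary to follow the Frostman constant of the measure under Lorentz rescaling. Return to the coordinates $(\theta,b)$, in which $W^i_\theta=S^i-A^i$ and $W^i_b=A^i+B^i+S^i$. Define
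\[
c=d+1-\alpha,\qquad\Phi(\theta)=\sup_{\theta<b<1-\theta}\Big(\limsup_{i\to\infty}W^i(\theta,b)-\alpha b\Big),\quad0\leq\theta<1/2.
\]
Then $\Phi(0)\leq0$, and $\Phi(\theta)-\theta$ is nonincreasing. Let $\rho$ be the indicator function of $\{m>n/2\}$. Call $\theta_0$ \emph{regular} if almost every point of $\Delta$ with $\theta=\theta_0$ is good. Given $\theta_0<\theta_1<1/2$, call a number $\nu$ \emph{available} on $[\theta_0,\theta_1]$ if $0\leq\nu\leq m(\theta_0)+\rho(\theta_0)$ and
\[
\int_{\theta_0}^{\theta_0+u}m+2\int_{\theta_0}^{\theta_0+u/2}\rho\geq\nu u\quad\text{for }0\leq u\leq\theta_1-\theta_0.
\]
The proof of the next lemma treats the gaps in a set of scales one at a time, as in Schnirelmann's inequality for sumsets.

\begin{lemma}\label{frostman}
Let $\theta_0$ be regular, with $k=k(\theta_0)\geq1$. Let $\nu_1\leq c$ and $\nu_2\leq\alpha$ be available on $[\theta_0,\theta_1]$, and put $\omega_j=(k+2-\nu_j)^{-1}$. Then
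\begin{equation}\label{oneside}
\frac{\Phi(\theta_1)-\Phi(\theta_0)}{\theta_1-\theta_0}\leq\omega_1(c-\nu_1).
\end{equation}
If $\omega_1+\omega_2\leq1$, then also
\begin{equation}\label{twoside}
\frac{\Phi(\theta_1)-\Phi(\theta_0)}{\theta_1-\theta_0}\leq\omega_1(c-\nu_1)+\omega_2(\alpha-k-2).
\end{equation}
\end{lemma}

\begin{proof}
Fix $b\in(\theta_1,1-\theta_1)$ and $\epsilon>0$. Translate the first coordinate so that $[\theta_0,\theta_1]$ becomes $[0,\Lambda]$, and let $h^i=W^i(0,\cdot)$. It will be shown that for any available $\nu$ there is $u\in[0,\Lambda]$, independent of $i$, such that
\begin{equation}\label{ray}
(k+2-\nu)\int_0^\Lambda S^i(\theta,b)\,d\theta\leq h^i(b+u)-h^i(b)-\nu u+O(\epsilon)+o(1).
\end{equation}

For $r\in[b,b+\Lambda]$ let $J_r$ be the segment from $(0,r)$ to $(r-b,b)$, and put $\sigma^i(r)=S^i(r-b,b)$. Since $\ell$ is constant on $J_r$, the number $\sigma^i(r)$ is the minimum of $S^i$ on $J_r$. Call $r$ \emph{rich} if $(0,r)$ and almost every point of $J_r$ are good and have $S>0$. For almost every other $r$, $\limsup\sigma^i(r)\leq0$. Choose a compact set $\mathcal R$ of rich points, omitting rich points of total measure at most $\epsilon$, and let $b+u=\max(\mathcal R\cup\{b\})$. By Fatou's lemma,
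\begin{equation}\label{fatou}
\limsup\int_b^{b+\Lambda}\sigma^i\leq\int_{\mathcal R}S(0,r)\,dr+\epsilon,\qquad\limsup\int_{b+u}^{b+\Lambda}\sigma^i\leq\epsilon.
\end{equation}

At $(0,r)$ with $r\in\mathcal R$, \eqref{L3} gives $A\geq\rho+(1-\rho)S$. Combined with \eqref{L1}, this yields
\begin{equation}\label{rich}
\liminf\big((h^i)'-\sigma^i\big)\geq A+B\geq\nu+(k+1-\nu)S.
\end{equation}
Up to one point, $[b,b+u]\setminus\mathcal R$ is a union of intervals $(r_0,r_1)$ with $r_1\in\mathcal R$. Let $s=r_1-r_0$, and integrate \eqref{dW} from $(0,r_0)$ to $(s,r_0)$ and then along $J_{r_1}$ to $(0,r_1)$. This gives
\[
h^i(r_1)-h^i(r_0)=\int_0^s(S^i-A^i)(\theta,r_0)\,d\theta+\int_0^s(2A^i+B^i)(\theta,r_1-\theta)\,d\theta.
\]
By Lemma~\ref{fill}(3), $S^i(\theta,r_0)\geq\sigma^i(r_0+\theta)$, and $A^i(\theta,r_0)\leq A^i(\theta',r_1-\theta')$ for $\theta'=(s+\theta)/2$. Therefore
\[
\int_{r_0}^{r_1}\big((h^i)'-\sigma^i\big)\geq\int_0^sB^i(\theta,r_1-\theta)\,d\theta+2\int_0^{s/2}A^i(\theta,r_1-\theta)\,d\theta.
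\]
Almost everywhere on $J_{r_1}$, $B\geq m$ and $A\geq\rho$. So the lower limit of the right side is at least $\nu s$. Since $(h^i)'-\sigma^i\geq0$, Fatou's lemma allows these bounds to be summed and combined with \eqref{rich}:
\[
\liminf\int_b^{b+u}\big((h^i)'-\sigma^i\big)\geq\nu u+(k+1-\nu)\int_{\mathcal R}S(0,r)\,dr.
\]
As $\nu\leq k+1$, this and \eqref{fatou} prove \eqref{ray}.

Replacing $W^i(\theta,b)$ by $W^i(\theta,-b)+(d+1)b$ replaces $(A^i,B^i,S^i)$ by $(1-S^i,n-B^i,1-A^i)$. Besides monotonicity and Proposition~\ref{local}, the argument above used only lower bounds for $A^i,B^i$ and upper bounds for $S^i$. It therefore applies to the reflected functions, with \eqref{L2} in place of \eqref{L1}. Hence for some $u'\in[0,\Lambda]$,
\begin{multline}\label{slab}
(k+2-\nu)\int_0^\Lambda(1-A^i(\theta,b))\,d\theta\\
\leq h^i(b-u')-h^i(b)+(d+1-\nu)u'+O(\epsilon)+o(1).
\end{multline}

Let $e^i(r)=h^i(r)-\alpha r$. Integrate $W^i_\theta=S^i+(1-A^i)-1$, using \eqref{slab} with $\nu_1$ and \eqref{ray} with $\nu_2$. The result is
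\begin{multline*}
W^i(\Lambda,b)-\alpha b\leq(1-\omega_1-\omega_2)e^i(b)+\omega_1e^i(b-u')+\omega_2e^i(b+u)\\
+\big(\omega_1(c-\nu_1)+\omega_2(\alpha-\nu_2)-1\big)\Lambda+O(\epsilon)+o(1).
\end{multline*}
Each value of $e^i$ has upper limit at most $\Phi(\theta_0)$, so \eqref{twoside} follows. Using $S^i\leq1$ instead of \eqref{ray} gives \eqref{oneside}, since $\omega_1\leq1$.
\end{proof}

\begin{theorem}\label{high}
For $d\geq4$ and $\frac{d+2}2\leq\alpha\leq d$,
\[
\gamma_d(\alpha)\leq\max\left\{\frac{\alpha+2-d}2,\ \frac{\alpha-1}d\right\}.
\]
\end{theorem}

\begin{proof}
Write the right side as $1-\delta$. Then
\begin{equation}\label{numbers}
0\leq\delta\leq1/2,\qquad c\geq1+2\delta,\qquad d\delta\leq c\leq d/2.
\end{equation}
Suppose that $G(1)>1-\delta$. Since $G(0)\leq0$, there is $\theta_*\in(0,1/2)$ at which $G(2\theta)-2(1-\delta)\theta$ is positive and attains its maximum over $[0,\theta_*]$. Put $\zeta(\theta)=1-g(2\theta)$, which is non-negative because $g\leq S$. Then
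\begin{equation}\label{tails}
\int_\theta^{\theta_*}(\zeta-\delta)\leq0\quad\text{for }0\leq\theta\leq\theta_*.
\end{equation}

Choose $a_j\downarrow0$ such that almost every point on the line $a=a_j$ is good, $g(a_j+2\theta)\to g(2\theta)$ almost everywhere, and the restrictions of $B+2S$ to these lines converge weak* to a function $D(\theta)$ on $[0,\theta_*]$. Since $F_\theta\leq0$, $D\geq F_0'$. Define
\[
q(\theta)=n+2g(2\theta)-D(\theta),\qquad\mathcal E(\theta)=\Phi(\theta)+\int_0^\theta(q-c+2\delta).
\]
Integrating \eqref{dW} along the same lines gives $G(0)+\int_0^\theta D\leq\Phi(\theta)+\alpha\theta$. This rearranges to $G(2\theta)-2(1-\delta)\theta\leq\mathcal E(\theta)$, and so $\mathcal E(\theta_*)>0$. To contradict \eqref{tails}, it suffices to find a non-negative, nondecreasing step function $\kappa$ such that
\begin{equation}\label{goal}
\mathcal E(\theta_*)\leq\int_0^{\theta_*}\kappa\cdot(\zeta-\delta).
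\end{equation}

Almost everywhere, the function $q$ satisfies
\begin{equation}\label{cost}
q\leq m,\qquad q\leq k\zeta,\qquad q\leq(n-1)\zeta+(m-n+1)_+.
\end{equation}
The first two bounds are the cases $0$ and $k(\theta)$ of Proposition~\ref{profile}(4). They imply the third unless $k=n$ and $\zeta<1$. In that case $g(2\theta)>0$, and \eqref{L1} together with $S\geq g$ gives $D\geq(n+2)g(2\theta)+\min(m,\zeta)$. Thus $q\leq\min\{m,n\zeta-\min(m,\zeta)\}\leq(n-1)\zeta$.

For $2\leq j\leq n$, let $\vartheta_j$ be the essential infimum of $\{\theta\leq\theta_*:k(\theta)\geq j\}$, or $\theta_*$ if this set is null. These points divide $[0,\theta_*]$ into intervals of three kinds. Intervals of length zero are ignored.

\emph{The interval $[0,\vartheta_2]$.} Here $m\leq1$, so $S-A\leq1-m$ by Proposition~\ref{local}. Integrating in $\theta$ for almost every $b$, and using that $W^i$ is nondecreasing in $b$, gives $\Phi(\vartheta_2)\leq\int_0^{\vartheta_2}(1-m)$. By \eqref{numbers} and $q\leq m$, it follows that $\mathcal E(\vartheta_2)\leq0$. Take $\kappa=0$ on this interval.

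\emph{The intervals $[\vartheta_j,\vartheta_{j+1}]$, $2\leq j<n$.} Let $w=\min(m/j,\zeta)1_{\{k=j\}}$, so that $q\leq(j-1)\zeta+w$ by \eqref{cost}. For $0<u\leq\delta$, let $\theta(u)$ be the last point of the interval at which $X(\theta)=\int_{\vartheta_j}^\theta(w-u)$ is minimal, and let $\theta(0)=\vartheta_j$. Then $\theta(u)$ is nondecreasing in $u$. The claim is that
\begin{equation}\label{layer}
\Phi(\theta)-\Phi(\theta(u))\leq\big(c-(j+1)\delta-u\big)(\theta-\theta(u))\quad\text{for }\theta(u)<\theta\leq\vartheta_{j+1}.
\end{equation}
There are regular points $\theta_0\downarrow\theta(u)$ such that $k(\theta_0)=j$ and $ju$ is available on $[\theta_0,\vartheta_{j+1}]$. For $u=0$ this follows from the definition of $\vartheta_j$. For $u>0$, consider the last point at which $X$ takes each value slightly above its minimum. Since $X$ is Lipschitz, these points have positive measure in every right neighbourhood of $\theta(u)$. Almost every such point $\theta_0$ is regular and has $w(\theta_0)\geq u$, and $w$ has mean at least $u$ on each $[\theta_0,\theta]$, as required.

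Apply Lemma~\ref{frostman} at these points with $\nu_1=\nu_2=ju$. If $j=n-1$, then \eqref{twoside} bounds the difference quotient of $\Phi$ by
\[
\frac{1-ju}{j+2-ju}\leq\max(u,1/j)-u\leq c-n\delta-u.
\]
The last step holds because $c-n\delta\geq\delta$ and
\[
(n-1)(c-n\delta)=(c-2\delta)+(n-2)(c-d\delta)\geq1.
\]
If $j\leq n-2$, then $s:=c-(j+1)\delta-u\geq2\delta-u$, and so
\begin{align*}
(j+2-ju)s-(c-ju)&=(j+1-ju)s-(j+1)\delta+(j-1)u\\
&\geq(j+1)\delta-2u-ju(2\delta-u)\geq(j-1)\delta-j\delta^2\geq0.
\end{align*}
Thus \eqref{oneside} bounds the difference quotient by $s$. In both cases \eqref{layer} follows on letting $\theta_0\downarrow\theta(u)$, since $\Phi(\theta)-\theta$ is nonincreasing.

For $u<u'$, the mean of $w$ on $[\theta(u),\theta(u')]$ is at most $u'$. By \eqref{layer}, the increment of $\mathcal E$ there is at most $\int((j-1)(\zeta-\delta)+u'-u)$. Summing over finer and finer partitions of $[0,\delta]$ gives
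\[
\mathcal E(\theta(\delta))-\mathcal E(\vartheta_j)\leq(j-1)\int_{\vartheta_j}^{\theta(\delta)}(\zeta-\delta).
\]
The case $u=\delta$ of \eqref{layer}, with $q\leq j\zeta$, gives
\[
\mathcal E(\vartheta_{j+1})-\mathcal E(\theta(\delta))\leq j\int_{\theta(\delta)}^{\vartheta_{j+1}}(\zeta-\delta).
\]
Take $\kappa=j-1$ before $\theta(\delta)$ and $\kappa=j$ after it.

\emph{The interval $[\vartheta_n,\theta_*]$.} Let $\Psi(\theta)=\sup_{[\theta,\theta_*]}\Phi$, which is nonincreasing. By \eqref{twoside} with $\nu_1=\nu_2=0$, $\Psi=\Phi$ at every regular point with $k=n$. Put $s=(m-n+1)_+$. Let $\theta_0$ be a regular Lebesgue point of $m$ and $\rho$ with $s(\theta_0)>0$. Then $k(\theta_0)=n$ and $\rho(\theta_0)=1$, so each $\nu\in[0,n+s)$ is available on sufficiently short intervals $[\theta_0,\theta_1]$. Apply \eqref{twoside} with $\nu_1=c$, so that $\omega_1=1/\alpha$, and with $\omega_2$ slightly less than $\min\{\frac1{2-s},\frac1c,1-\frac1\alpha\}$. It follows that almost everywhere on $\{s>0\}$,
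\[
-\Psi'\geq\min\left\{\frac c{2-s},\ 1,\ c-\frac c\alpha\right\}\geq s-(c-d\delta).
\]
For the last inequality, the first two entries are at least $s$, while by \eqref{numbers} the third is at least $c(1-2/d)\geq(d-2)\delta\geq1-(c-d\delta)$. The bound $-\Psi'\geq s-(c-d\delta)$ is trivial where $s=0$. Integrating it from regular points with $k=n$ that decrease to $\vartheta_n$ gives
\[
\Phi(\theta_*)-\Phi(\vartheta_n)\leq\int_{\vartheta_n}^{\theta_*}(c-d\delta-s).
\]
By the third bound in \eqref{cost}, the increment of $\mathcal E$ on this interval is at most $(n-1)\int(\zeta-\delta)$. Take $\kappa=n-1$.

The function $\kappa$ so defined is non-negative and nondecreasing, and satisfies \eqref{goal}. This contradiction shows that $G(1)\leq1-\delta$.
\end{proof}

\section{Decay of conical averages}\label{averages}

\begin{corollary}\label{decay}
The inequality \eqref{main} and the identities \eqref{four} and \eqref{higher} hold. In particular,
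\[
s_4(\alpha,2)=\max\left\{\frac{4-\alpha}2,\ \frac{6-\alpha}4\right\}\quad\text{for }0<\alpha\leq4.
\]
\end{corollary}

\begin{proof}
Let $\mu$ be supported in the unit ball, let $\|f\|_2=1$, and let $\gamma>\gamma_d(\alpha)$. By Cauchy--Schwarz and \eqref{gamma}, applied to a normalised dilate of $\mu$,
\[
\left|\int Ef(-Rx)\,d\mu(x)\right|^2\leq\|\mu\|\int|Ef(-Rx)|^2\,d\mu(x)\lesssim\|\mu\|c_\alpha(\mu)R^{\gamma-\alpha}\quad(R\geq1).
\]
The supremum of the left side over $f$ is comparable to the mean square of $\widehat\mu(R\,\cdot)$ over one piece of the cone. Hence $\beta(\alpha,\Gamma^d)\geq\alpha-\gamma_d(\alpha)$. Now \eqref{main} follows from Theorem~\ref{low} when $\alpha\leq\frac{d+2}2$, and from Theorem~\ref{high} otherwise. The identities follow by comparison with \eqref{upper} and the last line of \eqref{known}.
\end{proof}

Let $\mathcal D_d(s)$ be the supremum, over $f\in H^s(\RR^d)$, of the Hausdorff dimension of the set on which $e^{it\sqrt{-\Delta}}f$ fails to converge to $f$ as $t\to0$.

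\begin{corollary}
The formula $\mathcal D_d(s)=\max\{d+2-4s,\,d-2s\}$ holds for $d=4$ and all $\frac12<s\leq2$. For $d\geq5$ it holds when $\frac12<s\leq\frac{d-1}{2(d-2)}$ or $\frac{d-1}4<s\leq\frac d2$.
\end{corollary}

\begin{proof}
It is known that the formula is a lower bound for $\frac12<s\leq\frac d2$, and that $\mathcal D_d(s)\leq\alpha$ whenever $s>s_d(\alpha,2)$; see \cite{hkl} and \cite[Sections~1--2]{dhl}. In the stated ranges, Corollary~\ref{decay} gives $s>s_d(\alpha,2)$ for all $\alpha$ slightly larger than $\max\{d+2-4s,d-2s\}$.
\end{proof}

\begin{remark}\label{sphere}
The range left open is $d\geq5$ and $\frac{d+1}2<\alpha<d-\frac2{d-2}$. In particular, the conjecture of \cite{cho} for $L^2$ is undecided only when $d=5$ and $3<\alpha<\frac{13}3$, or when $d\geq6$ and $d-\frac2{d-3}\leq\alpha<d-\frac2{d-2}$. In the open range, \eqref{main} reads
\[
\beta(\alpha,\Gamma^d)\geq1+\max\left\{\frac{d-1}2,\ \frac{(d-1)(\alpha-1)}d\right\}.
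\]
The two entries of the maximum are the lower bounds of Mattila \cite{mattila} and of Du and Zhang \cite{dz} for the spherical exponent $\beta(\alpha-1,S^{d-1})$. On the other hand,
\[
\beta(\alpha,\Gamma^d)\leq1+\beta(\alpha-1,S^{d-1}).
\]
To see this, take the product of an $(\alpha-1)$-dimensional measure $\mu$ on $\RR^d$ with $(1+\cos2\pi Rt)\psi(t)\,dt$, for a narrow bump function $\psi$. The product is $\alpha$-dimensional, and its Fourier transform has modulus $\gtrsim|\widehat\mu(\xi)|$ at $(\xi,|\xi|)$ when $||\xi|-R|\leq1$. These points make up a fraction $\sim R^{-1}$ of the dilated cone, and averages of $|\widehat\mu|^2$ over annuli of unit width control averages over spheres. Any further improvement to \eqref{main} would therefore improve one of these two spherical bounds.
\end{remark}

\end{document}
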